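# Resolution of singularities and semistable reduction for local models of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Pappas's conjecture on equivariant resolution of local models for all tamely ramified groups, all minuscule cocharacters, all parahoric levels and all primes. For unramified groups at Iwahori level we construct a small semistable resolution, with no base change. It follows that, for $p>2$, every Shimura variety of abelian type with parahoric or pro-$p$ Iwahori level has a potentially semistable model, projective over its standard integral model. The main tool is the space of broken flow lines of loop rotation on a global Schubert scheme.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with integers $O$ and uniformizer $\varpi$. Let $G$ be a connected reductive $F$-group and $\mathcal G$ a parahoric model. Let $\mu$ be a conjugacy class of minuscule cocharacters, with reflex field $E$.

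We call $G$ *tame* if $G_{\rm ad}$ splits over a tamely ramified extension. We call it *essentially tame* if $G_{\rm ad}$ is a product of Weil restrictions of tame groups. Every $G$ is essentially tame if $p\ge5$.

Pappas–Zhu [PZ] and Levin [Le] attach a flat projective scheme to the adjoint datum. The *local model* $M$ is the normalization of its base change to $O_E$. Its generic fibre is the flag variety $\mathrm{Fl}_\mu$, and $\mathcal G$ acts on it through the parahoric model $\mathcal G_{\rm ad}$ of $G_{\rm ad}$. These are the local models used in [HPR, KPZ]; see [KP, Prop. 2.2.7], and [AGLR] for the intrinsic theory.

For $L/E$ finite, a *modification over $O_L$* is a flat projective $O_L$-scheme with a $\mathcal G_{\rm ad}$-action and an equivariant map to $M\otimes O_L$ that is an isomorphism on generic fibres. *Log smooth* always refers to the log structures defined by the special fibres, which are required to be fine and saturated.

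**Conjecture** (Pappas; [Pa, §2.12], [PRS, §8.4]). There is a modification over $O_E$ that is regular and whose special fibre is a possibly non-reduced divisor with simple normal crossings.

### Previous results

The cases where $M$ itself is semistable are classified, for $p$ odd and $G_{\rm ad}$ tame and absolutely simple, in [HPR]. At Iwahori level, beyond the Drinfeld case, the main results were:

- semistable resolutions for $\mathrm{GSp}_4$ and $\mathrm{GSp}_6$ (de Jong [dJ], Genestier [Ge1]);
- semistable resolutions for $\mathrm{GL}_4$ and $\mathrm{GL}_5$ (Görtz [Gö], Gora [Gor]);
- toroidal resolutions for $\mathrm{GL}_n$ with $\mu=(1,1,0,\dots,0)$ (Faltings [Fa2]).

The approach of [Fa2] and [Ge2] goes through Lafforgue's compactifications, whose smoothness is available only in special cases. Faltings [Fa1] also treated the Siegel parahoric.

At maximal parahoric level there are results of Pappas, Krämer, Pappas–Zachos, Zachos–Zhao and He–Luo–Shi; see [YZZ1, Table 1]. Most recently, Yang–Zachos–Zhao proved potential semistability at maximal parahoric level for many PEL data with $p$ odd [YZZ1]. They also proved the conjecture at that level for $\mathrm{GSp}_{2g}$ and split $\mathrm{GSO}_{2g}$ with the maximal isotropic cocharacters, again for $p$ odd [YZZ2].

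### New results

**Theorem A.** *If $G$ is tame, Pappas's conjecture holds for every $\mathcal G$, $\mu$ and $p$. The regular modification can be chosen log smooth over $O_E$.*

For the next theorem, let $G$ be unramified, $H$ a reductive $O$-model and $P\subset H$ a parabolic subgroup. Let $\mathcal G(O)\subset H(O)$ be the subgroup of elements that lie in $P$ modulo $\varpi$. Let $M_0$ be the flag scheme of $H$ of type $\mu$ over $O_E$, of relative dimension $d$. For $0\le i<d$, let $M_{i+1}$ be the blow-up of $M_i$ along the strict transform of the union of the $i$-dimensional $P$-orbit closures in the special fibre of $M_0$. This is the procedure that Genestier carried out in genus at most $3$.

**Theorem B.** *The scheme $M_d$ is strictly semistable over $O_E$ and is a modification of $M$. The components of its geometric special fibre correspond to the $P$-orbits in the flag variety. At Iwahori level, $M_d\to M$ contracts no divisor.*

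**Theorem C.** *If $G$ is essentially tame, in particular if $p\geq 5$, then $M$ has a strictly semistable modification over some finite extension of $E$.*

**Theorem D.** *Consider a Shimura variety of abelian type, a prime $p>2$, and a completion $E$ of the reflex field above $p$. Let the level be $K_pK^p$, with $K^p$ sufficiently small and $K_p$ either parahoric or the pro-$p$ radical of an Iwahori subgroup. Let $\mathscr S$ be the integral model of [KPZ], or in the second case the normalization of the Iwahori model in the Shimura variety. Then the Shimura variety has models, projective over $\mathscr S$, of the following kinds:*

1. *a strictly semistable model over a finite extension of $E$;*
2. *a regular log smooth model over $O_E$ with simple normal crossings special fibre, if the group is tame at $p$;*
3. *a strictly semistable model over $O_E$, if $K_p$ is parahoric and contained in a hyperspecial subgroup.*

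The proof uses only the local model diagram. It therefore also gives semistable models over $\mathbb Z_p$ of the Siegel modular varieties with Iwahori level, for every genus and every $p$.

Some extension of $E$ is needed in Theorem C. The paramodular local model for $\mathrm{GSp}_4$ is regular, and its special fibre consists of an open orbit and one point, with local equation $xy-zw=\varpi$. Any nontrivial modification has an exceptional divisor over that point, of multiplicity at least $2$.

For wildly ramified groups we do not prove the conjecture over $O_E$ itself. Theorem C does not cover wildly ramified absolutely simple factors, which occur only for $p=2,3$.

### Method

Lourenço [Lo, §§3.3, 4.2, 5] studies global Schubert schemes over the two-dimensional base $\mathbb Z[t]$. He describes parahoric loop groups as attractors for loop rotation twisted by a cocharacter. We use this flow on the global Schubert scheme over $O[u]$, before specializing $u$ to $\varpi$.

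The flow satisfies an algebraic Morse–Smale condition. As a result, its space of broken flow lines is a smooth stack with normal crossings boundary, although the Schubert scheme is singular. The attractor property makes this space equivariant.

The construction borrows several ideas:

- Drinfeld's interpolation of a $\mathbb G_m$-action [Dr];
- Knutson's resolution of Richardson varieties by broken orbits [Kn];
- the blow-ups of conical stratifications of MacPherson–Procesi [MP], in §2;
- torification [AJ, AKMW], in §4.

## 2. Proof of Theorem B

This section is independent of §§3–5. The construction commutes with unramified base change, and an extension of the identity of the generic fibre is unique if it exists. By descent we may assume that $H$ is split and that $P$ contains a split maximal torus. Write $\mathrm{Fl}=M_0$.

### 2.1. The rational map to the local model

The Pappas–Zhu group $\underline{\mathcal G}$ over $O[z]$ is here the dilatation of $H\times\mathbb A^1$ along $P$ at $z=0$. A $\underline{\mathcal G}$-torsor is thus an $H$-torsor with a reduction to $P$ along $z=0$. The Grassmannian $\mathrm{Gr}\to\mathbb A^1_u$ classifies $\underline{\mathcal G}$-torsors on the $z$-line trivialized away from $z=u$. Up to normalization, $M$ is the closure of $\mathrm{Fl}_F$ in the fibre $u=\varpi$.

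Put $\mathcal X=\mathrm{Fl}\times\mathbb A^1_u$. Let $e_\lambda\in \mathrm{Fl}$ be the torus-fixed points, where $\lambda$ runs over the Weyl orbit of $\mu$. Over $\mathcal X$ there is a universal modification $\mathcal E$ of the trivial $H$-torsor, given at $(ge_\lambda,u)$ by the loop $g\lambda(z-u)$.

Where $u$ is invertible, the standard $P$-reduction of the trivial torsor induces a section $s$ of the flag bundle $\mathcal E|_{z=0}/P$. In the trivialization just described,
$$s(ge_\lambda,u)=\lambda(-u)^{-1}g^{-1}P.\tag{1}$$
This section is $P$-equivariant. An extension of $s$ to a blow-up of $\mathcal X$ gives a map from that blow-up to $\mathrm{Gr}$.

### 2.2. The tower over $O[u]$

Call *strata* the subschemes $C\times\{0\}\subset\mathcal X$, where $C$ is a $P$-orbit. Dimensions are taken relative to $O$.

Put $\mathcal X_0=\mathcal X$. For $0\le i\le d$, let $Z_i\subset\mathcal X_i$ be the schematic closure of the strata of dimension $i$, and let $\mathcal X_{i+1}$ be the blow-up along $Z_i$. This makes sense because the earlier centres lie over strata of smaller dimension. Let $E_i$ be the inverse image of $Z_i$ in $\widetilde{\mathcal X}=\mathcal X_{d+1}$. These operations commute with flat base change and are $P$-equivariant.

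**Proposition 2.1.**

(a) *Each $Z_i$ is smooth over $O$, and the strata of dimension $i$ are dense in its fibres.*

(b) *The scheme $\widetilde{\mathcal X}$ is smooth over $O$. Every intersection of the $E_i$ is smooth over $O$ of the expected codimension, and $\operatorname{div}(u)=\sum E_i$.*

(c) *The section $s$ extends to $\widetilde{\mathcal X}$.*

*Proof.* We prove the assertions over the complement of the strata of dimension $<c$, by descending induction on $c$. For $c=d+1$ this is the locus $u\neq0$, where there is nothing to prove.

Let $C=Pe_\lambda$ have dimension $c$. The big cell around $e_\lambda$ is
$$A=\prod_{\langle\alpha,\lambda\rangle=1}U_\alpha .$$
Since $\lambda$ is minuscule, $A$ is a vector group, and conjugation by $\lambda(t)$ is multiplication by $t$. Write $A=A'\times A''$, where $A'=A\cap P$ and $A''$ is the product of the remaining root groups. Then $\dim A'=c$.

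Put $V=A''\times\mathbb A^1_u$ and $V^*=V\smallsetminus0$. The $P$-translates of the chart $A'\times V\subset\mathcal X$ cover $C\times 0$, so it suffices to work on this chart.

A stratum is stable under $A'$ and under $\lambda$. So it meets the chart in $A'\times S$, with $S\subset V$ stable under scaling. For $C$ itself, $S=0$ by dimension. For any other stratum meeting the chart, $S\subset V^*$, so that stratum has dimension $>c$. Hence the tower over the chart is the product of $A'$ with a tower $(V_i)$ over $V$. The induction hypothesis applies to its restriction $(V_i^*)$ over $V^*$.

The first nontrivial step is $V_{c+1}=\mathrm{Bl}_0V$. Consider the $\mathbb G_m$-torsor
$$\beta:V^*\times\mathbb A^1\to \mathrm{Bl}_0V,\qquad (v,t)\mapsto tv .$$
For each remaining stratum, $\beta^{-1}(S)=S\times\mathbb G_m$. By induction on $i>c$, the pullback of $V_i$ along $\beta$ is $V_i^*\times\mathbb A^1$, and its centre is the product of the centre of $V_i^*$ with $\mathbb A^1$. The divisor $E_c$ pulls back to $t=0$, and $u$ pulls back to $tu$. This proves (a) and (b).

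By (1), the section on the chart is
$$s(a',a'',u)=\lambda(-u)^{-1}(a'')^{-1}P .$$
Replace $(a'',u)$ by $(\lambda(t)a''\lambda(t)^{-1},tu)$. The right side does not change, because $\lambda(t)\in P$. Thus $s\circ\beta$ is the pullback of $s|_{V^*}$ along the first projection, and it extends by the induction hypothesis. The extension descends along $\beta$, since the flag bundle is separated and $u\ne0$ is schematically dense. This proves (c). ∎

### 2.3. Specialization

The hypersurface $u=\varpi$ meets $Z_i\subset\{u=0\}$ transversally, in the special fibre of $Z_i$. So by (a), the tower $(\mathcal X_i)$ restricts to the tower $(M_i)$. The last centre $Z_d$ is a Cartier divisor, so $\widetilde{\mathcal X}$ restricts to $M_d$.

By (b), $M_d$ is strictly semistable, with one geometric component for each orbit. By (c) and normality, $M_d$ maps to $M$. The centres are stable under $\mathcal G_{\rm ad}$, and the map is equivariant because it is so on generic fibres.

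At Iwahori level, the geometric special fibre of $M$ has a component for each $\lambda$ in the Weyl orbit of $\mu$ [PZ, §9]. So no component of $M_d$ is contracted. This proves Theorem B. ∎

**Remark 2.2.** Gora [Gor] reports a calculation according to which Genestier's candidate does not map to $M$ for $\mathrm{Gr}(2,5)$. The tower written in the introduction of [Gor] stops one step before ours, omitting the Schubert divisor. I have not checked whether this explains the discrepancy.

Here is a separate check of (c) for $\mathrm{GL}_n$. On $A''$ the universal subspace has a basis $e_j+\sum_{k\notin J,\,k>j}a_{kj}e_k$, with $j\in J$. The map to the $i$-th Grassmannian of the lattice chain multiplies the first $i$ coordinates by $u$. Its base ideal is generated by the maximal minors of the matrix obtained by stacking $u\cdot\mathrm{Id}$ on $(a_{kj})_{j\le i<k}$. These are forms of a single degree on $V$, so the same induction makes the ideal invertible.

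## 3. Broken flow lines

Let $R$ be the ring of integers of a $p$-adic field, and put $\mathbb A=\operatorname{Spec}R[u]$. Let $\mathbb G_m$ act on $\mathbb A$ by $t\cdot u=t^Nu$, where $N\geq1$. A function has *weight* $r$ if $f(t\cdot x)=t^rf(x)$. For a scheme over $\mathbb A$, a subscript $a$ denotes its fibre over a point $a$ of $\mathbb A$.

Suppose we are given $X$ and $\mathcal H$ with the following properties.

**(F1)** $X\subset\mathbb P^m\times\mathbb A$ is a closed subscheme, stable under a diagonal action $t\cdot[\xi_j]=[t^{m_j}\xi_j]$. Its restriction $X^\circ$ to $u\ne0$ is smooth over $\mathbb A$.

**(F2)** $\mathcal H$ is a smooth affine group scheme over $\mathbb A$ with connected fibres. The group $\mathbb G_m$ acts on it by group isomorphisms $\mathcal H_a\to\mathcal H_{t^Na}$, and $\mathcal H$ acts $\mathbb G_m$-equivariantly on $X$. The maps $h\mapsto t^{-1}\cdot h$ extend to a homomorphism
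$$\varphi_{t,a}:\mathcal H_{t^Na}\to\mathcal H_a$$
of group schemes over the whole $(t,a)$-plane.

**(F3)** At every geometric fixed point $o\in X$, the tangent vectors of negative weight to the fibre of $X\to\mathbb A$ lie in $\operatorname{Lie}(\mathcal H)\cdot o$.

**Theorem 3.1.** *Let $b\neq0$ lie in the maximal ideal of $R$. Then there is a log smooth $R$-scheme with an $\mathcal H_b$-action and an equivariant projective map to $X_b$ that is an isomorphism on generic fibres.*

The proof occupies this section and the next.

### 3.1. Levels

Shift the weights so that $1\le m_j\le n$. For a geometric point $x$, let $\ell^+(x)$ and $\ell^-(x)$ be the largest and smallest $m_j$ with $\xi_j(x)\ne0$. On the fixed locus these agree and define a locally constant function, the *level*.

The point $\lim_{s\to0}s\cdot x$ is fixed, of level $\ell^-(x)$. If $u(x)=0$, then $\lim_{s\to\infty}s\cdot x$ is fixed, of level $\ell^+(x)$.

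**Lemma 3.2.** *For geometric points $h\in\mathcal H_0$, $x\in X_0$ and $y\in X_a$,*
$$\ell^+(hx)=\ell^+(x),\qquad \ell^-(\varphi_{0,a}(h)y)=\ell^-(y).$$

*Proof.* Put $h_\infty=\varphi_{0,0}(h)=\lim_{s\to\infty}s\cdot h$. This element is fixed, so it preserves the fixed locus of $X$. It preserves levels because $\mathcal H_0$ is connected. The first formula now follows from
$$\lim_{s\to\infty}s\cdot(hx)=h_\infty\lim_{s\to\infty}s\cdot x .$$

By density, $s\cdot\varphi_{t,a}(h)=\varphi_{t/s,\,s^Na}(h)$ for all $t$. Hence $\lim_{s\to0}s\cdot\varphi_{0,a}(h)=h_\infty$, which gives the second formula in the same way. ∎

The open sets
$$U_i=\{x: u(x)\ne0\ \text{ or }\ \ell^+(x)\ge i\}$$
are therefore stable under $\mathcal H$ and $\mathbb G_m$. We have $U_1=X$ and $U_{n+1}=X^\circ$. The set $U_i$ is covered by $U_{i+1}$ and the affine charts $\Omega_j=\{\xi_j\ne0\}$ with $m_j=i$.

### 3.2. Flowing past one level

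Let $\Gamma\subset X\times_RX\times\mathbb A^1$ be the schematic closure of
$$\{(x,y,t):\ t\ne0,\ x=t\cdot y\}.$$
On $\Gamma$ we have
$$u(x)=t^Nu(y),\qquad \xi_j(x)\xi_k(y)=t^{m_j-m_k}\xi_k(x)\xi_j(y)\quad(m_j\ge m_k).\tag{2}$$
In particular, at $t=0$ we have $u(x)=0$ and $\ell^+(x)\le\ell^-(y)$.

Let $D_i\subset\Gamma$ be the union of the open set $\{t\ne0,\ x\in U_i\}$ and the open sets $\Gamma\cap(\Omega_j\times\Omega_j\times\mathbb A^1)$ with $m_j=i$. By (2), the points of $D_i$ with $t=0$ are exactly the points $(x,y,0)\in\Gamma$ with $\ell^+(x)=i=\ell^-(y)$. Put
$$D_i^\circ=\{(x,y,t)\in D_i:\ y\in U_{i+1}\}.$$

The torus $\mathbb G_m^2$ acts on these schemes by $(x,y,t)\mapsto(s\cdot x,\,s'\cdot y,\,st/s')$. The group $\mathcal H$, taken over $u(x)$, acts by
$$h(x,y,t)=(hx,\ \varphi_{t,u(y)}(h)y,\ t).\tag{3}$$
Indeed, this formula preserves the locus $t\ne0$ of $\Gamma$. It preserves $\Gamma$ because $\mathcal H$ is flat. It preserves $D_i$ and $D_i^\circ$ by Lemma 3.2.

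Let $m_j=i$ and $\Omega_j=\operatorname{Spec}A$, with $A=\bigoplus A_r$ graded by weight. By (2), the part of $D_i$ where $x\in\Omega_j$ is $\Gamma\cap(\Omega_j\times\Omega_j\times\mathbb A^1)$. In the coordinates $(x,t)$, its ring is
$$A[t][\,t^{-r}A_r: r\in\mathbb Z\,]=\bigoplus_{r\in\mathbb Z}I_r\,t^{-r},\qquad I_r=A\cdot A_{\ge r}.\tag{4}$$

For $r>0$, the ideal $I_r$ cuts out $\Omega_j\smallsetminus U_{i+1}$ as a set. These ideals glue, with the unit ideal on $U_{i+1}$, to ideals on $U_i$. The open set $D_i^\circ$ is the complement of the common zero locus of the terms with $r>0$ in (4). So its quotient by $s'$ is the weighted blow-up
$$B_i=\operatorname{Proj}\bigoplus_{r\ge0}I_r,$$
which is projective over $U_i$.

The next proposition is the key step. In it, $\mathcal H$ is taken over $u(y)$.

**Proposition 3.3.** *The morphism*
$$\Phi:\mathcal H\times_{\mathbb A}D_i\to X\times\mathbb A^1,\qquad (h;x,y,t)\mapsto(hy,t)$$
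*is smooth.*

*Proof. Reduction to fixed points.* The assertion is clear where $t\ne0$. By translation in $\mathcal H$, the non-smooth locus is the inverse image of a closed subset of $D_i$. This subset is stable under $\mathbb G_m^2$.

Given $(x,y,0)\in D_i$, let $s\to\infty$ and $s'\to0$. By (2), the limit is a point $(o,o,0)\in D_i$, with $o$ fixed of level $i$. So it suffices to prove smoothness at $(1;o,o,0)$.

*Local equations.* Let $o\in\Omega_j=\operatorname{Spec}A$, and put $A^-=A\cdot A_{<0}$. Choose homogeneous elements $f_1,\dots,f_q$, of weights $-n_k<0$, whose images form a basis of $A^-\otimes_A\kappa(o)$.

The annihilator of $A^-/(f_1,\dots,f_q)$ is a homogeneous ideal that does not vanish at $o$. All elements of nonzero weight vanish at $o$. So after inverting an element of weight zero, we may assume that $A^-=(f_1,\dots,f_q)$.

In the coordinates $(y,t)$, the ring (4) becomes $A[t][\,t^rA_r:r<0\,]$. It is generated over $A[t]$ by the elements $c_k=t^{-n_k}f_k$. Indeed, if $a=\sum a_kf_k$ has weight $r<0$, with $a_k$ of weight $r+n_k$, then
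$$t^ra=\sum(t^{r+n_k}a_k)\,c_k,$$
and we conclude by induction on $-r$. Thus $D_i$ is locally a closed subscheme of
$$D'=\{(y,t,c)\in\operatorname{Spec}A\times\mathbb A^1\times\mathbb A^q:\ f_k(y)=t^{n_k}c_k\},$$
and the two agree where $t\ne0$. Our point is $(o,0,0)$.

*Transversality.* Send $a\in A$ to the class in $A^-\otimes\kappa(o)$ of its negative-weight part. This map is an $R[u]$-derivation at $o$. The Leibniz rule is clear if one factor has weight zero. If both factors have nonzero weight, both sides vanish.

The coordinates of this derivation are tangent vectors $\partial_k$ that vanish on $A_{\ge0}$ and satisfy $\partial_kf_l=\delta_{kl}$. By (F3), they lie in $\operatorname{Lie}(\mathcal H)\cdot o$.

Now substitute $y'=hy$. Then $\mathcal H\times_{\mathbb A}D'$ is defined, in an open subset of $\mathcal H\times_{\mathbb A}X\times\mathbb A^1\times\mathbb A^q$, by the equations
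$$f_k(h^{-1}y')=t^{n_k}c_k .$$
The ambient scheme is smooth over $X\times\mathbb A^1$. At our point, the derivatives of these $q$ equations in the $h$-direction are independent, by the previous paragraph. So $\mathcal H\times_{\mathbb A}D'\to X\times\mathbb A^1$ is smooth there.

In particular, $t$ is a nonzerodivisor on $D'$ near $(o,0,0)$. Hence $D_i=D'$ near that point, and the proposition follows. ∎

### 3.3. Flowing past all levels

Put $Y_{n+1}=X^\circ$ and $Y_i=D_i^\circ\times_{U_{i+1}}Y_{i+1}$. The scheme $Y_i$ maps to $U_i$ by the first coordinate of $D_i^\circ$. Thus
$$Y:=Y_1=\{(x_1,\dots,x_{n+1};t_1,\dots,t_n):\ (x_i,x_{i+1},t_i)\in D_i^\circ\}.$$
The function $\varepsilon=u(x_{n+1})$ is a unit on $Y$. Writing $u$ for $u(x_1)$, we have
$$u=\varepsilon\,(t_1\cdots t_n)^N.\tag{5}$$

Iterating (3) gives an action of $\mathcal H$ on each $Y_i$. It lifts the action on $U_i$ and fixes $\varepsilon$ and the $t_k$.

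The torus $T=\mathbb G_m^n=\{(s_2,\dots,s_{n+1})\}$ acts on $Y$ by
$$x_i\mapsto s_i\cdot x_i,\qquad t_i\mapsto s_it_i/s_{i+1},\qquad\text{where } s_1=1.$$
This action commutes with $\mathcal H$. Over $u\neq0$ we have $Y=X^\circ\times T$. The stack $[Y/T]$ is the space of broken flow lines.

**Proposition 3.4.**

(a) *The map $(t_1,\dots,t_n,\varepsilon):Y\to\mathbb A^n_R\times\mathbb G_m$ is smooth.*

(b) *The torus $T$ acts with finite stabilizers. There is a geometric quotient $\pi:Y\to\overline X$, with $\pi$ affine and $\overline X$ projective over $X$.*

*Proof.* (a) We show by descending induction that $(t_i,\dots,t_n,\varepsilon)$ is smooth on $Y_i$. For $i=n+1$ this is (F1).

Since $Y_{i+1}\to U_{i+1}$ is equivariant, the map
$$\mathcal H\times_{\mathbb A}Y_i\to Y_{i+1}\times\mathbb A^1,\qquad (h,\delta,\eta)\mapsto(h\eta,t_i)$$
is a base change of the restriction of $\Phi$ to $D_i^\circ$. Here $\delta\in D_i^\circ$ and $\eta\in Y_{i+1}$. So this map is smooth.

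The functions $t_{i+1},\dots,t_n,\varepsilon$ are $\mathcal H$-invariant. Hence $(t_i,\dots,t_n,\varepsilon)$ is smooth on $\mathcal H\times_{\mathbb A}Y_i$. It is then smooth on $Y_i$, because the projection to $Y_i$ is smooth and surjective.

(b) Suppose that $(s_i)$ fixes a geometric point. If $t_i\ne0$, then $s_{i+1}=s_i$. If $t_i=0$, then $\ell^-(x_{i+1})=i$ and $x_{i+1}\in U_{i+1}$. So $x_{i+1}$ is not a fixed point, and $s_{i+1}$ lies in a finite group. Thus stabilizers are finite, all orbits are closed, and any good quotient is geometric.

Suppose inductively that $Y_{i+1}$ has a good quotient $Q_{i+1}$ by $(s_{i+2},\dots,s_{n+1})$. Suppose also that $Q_{i+1}$ is projective over $U_{i+1}$, with a relatively ample line bundle linearized for $s_{i+1}$. Good quotients by tori commute with base change. So the quotient of $Y_i$ by the same torus is
$$W=D_i^\circ\times_{U_{i+1}}Q_{i+1}.$$
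It is projective over $D_i^\circ$, with a $\mathbb G_m^2$-linearized relatively ample bundle $\mathcal L$.

Locally over $B_i$, the scheme $D_i^\circ$ is affine and has a unit $f$ of some $s_{i+1}$-weight $r>0$. A section $\sigma$ of $\mathcal L^k$ of weight $w$ then gives an invariant section $\sigma^rf^{-w}$ with the same zeros. So every point of $W$ is semistable relative to $B_i$.

The relative Proj of the algebra of invariant sections is therefore a good quotient $Q_i$ of $W$ by $s_{i+1}$. It is projective over $B_i$, hence over $U_i$, and it has an $s_i$-linearized relatively ample bundle. Take $\overline X=Q_1$. ∎

The scheme $\overline X$ is normal, carries an action of $\mathcal H$, and equals $X^\circ$ where $u\ne0$.

## 4. Making the quotient log smooth

The finite stabilizers may act nontrivially along the boundary strata, so $\overline X$ need not be log smooth. One further blow-up corrects this. The stabilizers may be non-reduced, so we give the details.

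Let $\Lambda$ be the character group of $T$. The weights of $t_1,\dots,t_n$ form a basis of $\Lambda$. Let $t^\lambda$ be the Laurent monomial in the $t_i$ of weight $\lambda$, and put
$$\mathfrak a_\lambda=t^{-\lambda}(\pi_*\mathcal O_Y)_\lambda\subset\mathcal O_{\overline X}[1/u].$$
This is a coherent $\mathcal H$-stable fractional ideal, trivial where $u\ne0$.

Choose an integer $r\geq1$ that kills all stabilizers. Let $\widehat X$ be the normalized blow-up of $\overline X$ along $\prod\mathfrak a_\lambda$, where $\lambda$ runs over representatives of $\Lambda/r\Lambda$. Since $\mathcal H$ is smooth, it acts on $\widehat X$. We write monoids multiplicatively.

**Proposition 4.1.** *Étale locally at every closed point with $u=0$ and residue characteristic $p$, the scheme $\widehat X$ is isomorphic over $\mathbb A$ to the product of an affine space with $\operatorname{Spec}R[P']$. Here $P'$ is a finitely generated saturated submonoid of a lattice, and:*

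- *$u$ lies in $P'$;*
- *$u$ is not a $p$-th power in $P'^{\rm gp}$;*
- *$P'[1/u]$ is a group.*

*Proof.* We may replace $R$ by its strict henselization, with residue field $k$. Let $y\in Y(k)$ with $u(y)=0$. Let $C=\bigoplus_\Lambda C_\lambda$ be the étale stalk of $\pi_*\mathcal O_Y$ at $\pi(y)$. Then $C_0$ is the strict local ring of $\overline X$.

A homogeneous element of $C$ that does not vanish at $y$ is a unit, because its zero locus is closed, invariant and disjoint from the closed fibre of $\pi$. The weights of these units form a subgroup $\Lambda_y$ of finite index, and the orbit of $y$ is $\operatorname{Spec}k[\Lambda_y]$. Put
$$\Xi=\Lambda/\Lambda_y,\qquad I=\{i:t_i(y)=0\}.$$

*Step 1: coordinates.* By Proposition 3.4(a), the differentials over $R$ of $t_1,\dots,t_n,\varepsilon$ are independent at $y$. Let $L_1$ be the free abelian group on $\varepsilon$ and the $t_i$ with $i\notin I$.

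Enlarge $L_1$ to a lattice $L$ by adjoining homogeneous units whose weights form a basis of $\Lambda_y/(p\Lambda_y+\operatorname{wt}L_1)$. The differentials remain independent. To see this, restrict a linear relation to the orbit. There $dt_i=0$ for $i\in I$, and the logarithmic differential of a unit is its weight in $\Lambda_y\otimes k$. So the coefficients of the new units vanish, and then all coefficients do.

The subgroup $\operatorname{wt}L\subset\Lambda_y$ has finite index prime to $p$. Let $K\subset L$ be the kernel of $\operatorname{wt}$. Choose a basis $\lambda_1,\dots,\lambda_n$ of $\Lambda_y$ and a basis $l_1,\dots,l_n$ of a complement to $K$, such that $\operatorname{wt}l_a=r_a\lambda_a$ with $p\nmid r_a$. As $C_0$ is strictly henselian, $l_a=e_a^{r_a}$ for a unit $e_a$ of weight $\lambda_a$. After moving $y$ in its orbit, we may assume that all $e_a(y)=1$.

The $de_a$ span the cotangent space of the orbit. So we can choose homogeneous elements $y_1,\dots,y_m$, vanishing on the orbit, such that the following functions are étale coordinates at $y$: a basis of $K$, the $e_a$, the $t_i$ for $i\in I$, and the $y_j$.

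By (5), $u$ belongs to a basis of the lattice generated by $L$, the $t_i$ and the $y_j$. That lattice has index prime to $p$ in the lattice of all Laurent monomials in our coordinates. So $u$ is not a $p$-th power in the latter.

*Step 2: the quotient.* Let $P$ be the monoid generated by $K$, the $t_i$ for $i\in I$, and the $y_j$. It is graded by $\Xi$, with pieces $P_\chi$. Setting $e_a=1$ identifies the Laurent monomials of weight zero with $P_0^{\rm gp}$. Hence $u\in P_0$ is not a $p$-th power in $P_0^{\rm gp}$.

The ring $\overline C=C/(e_a-1)_a$ is $\Xi$-graded, and $C_\lambda$ maps isomorphically onto $\overline C_{\bar\lambda}$. The ring $\overline C$ is finite over $C_0$. It is local, since $y$ is the only point of its orbit where all $e_a=1$. By Step 1, it is therefore the henselization of $R[P]$ at a point where all $t_i$ and $y_j$ vanish.

The ring $R[P]$ is finite over $R[P_0]$, and this point is the only one above its image. So $\overline C=R[P]\otimes_{R[P_0]}R[P_0]^h$ as graded rings. Taking graded pieces gives
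$$C_0=R[P_0]^h,\qquad C_\lambda\cong R[P]_{\bar\lambda}\otimes_{R[P_0]}C_0 .$$
Thus, up to a monomial factor, $\mathfrak a_\lambda$ is generated by $P_{\bar\lambda}$.

*Step 3: the blow-up.* Before normalization, a chart of the blow-up is obtained by choosing $m_\chi\in P_\chi$ for each $\chi\in\Xi$, with $m_0=1$. Its monoid $\widehat P$ is generated by the fractions $m/m_\chi$ with $m\in P_\chi$.

Let $J$ be the set of $j$ such that $y_j$ divides no $m_\chi$, and let $\chi_j$ be the degree of $y_j$. Let $P''$ be generated by those $m/m_\chi$ in which no $y_j$ with $j\in J$ occurs. If $m=y_jm'$ with $j\in J$, then
$$\frac m{m_\chi}=\frac{y_j}{m_{\chi_j}}\cdot\frac{m_{\chi_j}m'}{m_\chi}.$$
By induction on the degree in these variables, $\widehat P$ is the product of $P''$ and the free monoid on the elements $y_j/m_{\chi_j}$, $j\in J$. Also $u\in P''$.

It remains to show that $P''[1/u]$ is a group. By (5), every Laurent monomial of degree zero in $K$ and the $t_i$ is a unit of $P''[1/u]$. The degrees of the $t_i$, $i\in I$, generate the finite group $\Xi$. So each $P_\chi$ contains a monomial $\tau_\chi$ in these variables.

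For $j\notin J$, the element $y_j'=y_j/\tau_{\chi_j}$ lies in $P''[1/u]$. Up to a unit, $m_\chi/\tau_\chi$ is a product of such elements $y'_j$, and its inverse $\tau_\chi/m_\chi$ lies in $P''$. Each $j\notin J$ occurs in some $m_\chi$, so each $y_j'$ is a unit. Every generator of $P''$ is a unit times a Laurent monomial in the $y_j'$. Hence $P''[1/u]$ is a group.

Take for $P'$ the saturation of $P''$. ∎

*Proof of Theorem 3.1.* The map $\mathbb Z\to P'^{\rm gp}$ given by $u$ is injective, and its cokernel has no $p$-torsion. By Kato's criterion [Ka1, Thm 3.5], the charts of Proposition 4.1 are log smooth over $(\mathbb A,\{u=0\})$. Their log structure is trivial exactly where $u\ne0$.

Their saturated base change along $u\mapsto b$ is then log smooth over $R$, hence log regular. So it is normal, and its log structure is the one defined by the special fibre [Ka2, Thms 8.2, 4.1, 11.6]. It is finite over the fibre at $b$ and agrees with it generically, so it is the normalization of that fibre. The normalization of $\widehat X_b$ therefore has the required properties. ∎

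## 5. Proofs of Theorems A and C

### 5.1. Log blow-ups

We use the following standard facts about log smooth schemes of finite type over the integers of a $p$-adic field.

**(L1)** The normalization of a product of such schemes is log smooth. So is the normalization of a base change to a finite extension. These normalizations are the saturated fibre products [Ka1, Ka2].

**(L2)** After log blow-ups, such a scheme becomes regular with simple normal crossings special fibre. This is [Ni, Thm 5.10], followed by a barycentric subdivision.

**(L3)** After a finite extension, normalization and log blow-ups, it becomes strictly semistable. This is the Knudsen–Mumford–Waterman theorem [KKMS]; see [Sa] for its logarithmic form.

Log blow-ups are projective, preserve log smoothness, and do not change the generic fibre.

**Lemma 5.1.** *An action of a smooth group scheme $\mathcal K$ with connected fibres on a log smooth scheme $Z$ lifts to every log blow-up of $Z$.*

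*Proof.* The action and the projection $\mathcal K\times Z\to Z$ are smooth, hence strict. The centre is a coherent ideal of the characteristic sheaf of monoids of $Z$. Its two pullbacks are coherent ideals of the characteristic sheaf of $\mathcal K\times Z$.

On each geometric fibre $\mathcal K\times\{\bar z\}$ this sheaf is constant, so both ideals are locally constant there. They agree at the identity, hence on the whole fibre. Since log blow-ups commute with base change, the action lifts. ∎

Such actions also lift to normalizations. So Theorem A follows once we have a log smooth modification over $O_E$, and Theorem C follows once we have one over some finite extension. By (L1), we may assume that $G$ is adjoint.

### 5.2. Rotation of the Pappas–Zhu group

Let $G$ be tame and adjoint. Let $\breve O$ be the ring of integers of the completed maximal unramified extension $\breve F$. Let $x$ be the barycentre of the facet of $\mathcal G$ in the building over $\breve F$. It is a rational point fixed by Frobenius.

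We recall the group scheme $\underline{\mathcal G}$ over $O[z]$ from [PZ, §3 and Thm 4.1]; see also [HPR, §2.2].

1. It is smooth and affine with connected fibres, and it specializes to $\mathcal G$ at $z=\varpi$.
2. Over $\breve O[z^{\pm1}]$ it is $(\operatorname{Res}_{\breve O[v^{\pm1}]/\breve O[z^{\pm1}]}H)^{\gamma}$. Here $v^e=z$ with $p\nmid e$, and $H$ is the pinned split form. The automorphism $\gamma$ multiplies $v$ by a primitive $e$-th root of unity and acts on $H$ by a pinned automorphism.
3. Over $\breve F[[z]]$ it is the parahoric group scheme of $x$, under the standard identification of apartments.
4. Its descent datum to $O[z]$ is the quasi-split Frobenius, composed with conjugation by an $\breve O[z^{\pm1}]$-point of the normalizer of the maximal torus. The induced map of the apartment fixes $x$.

Let $x_0$ be the origin of the apartment given by the pinning. Choose $N$, divisible by $e$ and by the ramification index of $E/F$, such that $\nu=N(x-x_0)$ is a cocharacter. This cocharacter is $\gamma$-invariant.

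For invertible $t$ and $a$, define $\varphi_{t,a}:\underline{\mathcal G}_{t^Na}\to\underline{\mathcal G}_a$ over $\breve O$ by
$$\varphi_{t,a}(g)(v)=\nu(t)\,g(t^{N/e}v)\,\nu(t)^{-1}.$$

**Lemma 5.2.** *The homomorphism $\varphi$ extends over the whole $(t,a)$-plane and descends to $O$.*

*Proof.* Let $\alpha$ be a root of $H$ or $0$, and let $\mathfrak h_\alpha\subset\operatorname{Lie}H$ be its weight space. Give $\mathfrak h_\alpha v^j$ the degree
$$N\big(\alpha(x-x_0)+j/e\big).$$
This grades the $\gamma$-invariants $\mathfrak g=\operatorname{Lie}\underline{\mathcal G}\otimes\breve O[z^{\pm1}]$. On sections of degree $r$, the map $\varphi$ acts by $t^r$.

A vector bundle on $\operatorname{Spec}\breve O[z]$ is determined by its restriction to $z\ne0$ and its lattice over $\breve F[[z]]$. So (3) gives
$$\operatorname{Lie}\underline{\mathcal G}\otimes\breve O[z]=\mathfrak g_{\ge0}.\tag{6}$$
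Hence $\operatorname{Lie}\varphi$ extends over $\breve O[t,a]$. By the exponential map, $\varphi$ extends over $\breve F[t,a]$ on the formal completions along the identity sections.

Let $f$ be a function on the target of $\varphi$. The source is smooth over $\breve O[t,a]$ with connected fibres. The only possible poles of $\varphi^*f$ are along $t=0$ and $a=0$. Each of these divisors is integral and of generic characteristic zero. So its ring of functions injects into its completion along the identity section, after inverting $p$. A pole would therefore be visible in the formal expansion, where there is none. Thus $\varphi$ extends.

By (4), Frobenius permutes the spaces $\mathfrak h_\alpha v^j$ as it permutes the corresponding affine functions on the apartment. It fixes $x$, so it preserves degrees and commutes with $\operatorname{Lie}\varphi$. In characteristic zero, a homomorphism from a connected group is determined by its differential. So Frobenius commutes with $\varphi$, and $\varphi$ descends. ∎

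The formula $t\cdot g=\varphi_{t^{-1},\,t^Na}(g)$ now defines an action of $\mathbb G_m$ on $\underline{\mathcal G}$, lifting $z\mapsto t^Nz$.

Let $\mathrm{Gr}\to\mathbb A^1_u$ be the Grassmannian of $\underline{\mathcal G}$-torsors trivialized away from $z=u$. It is ind-projective [PZ, Prop. 6.5]. Let $L^+\underline{\mathcal G}$ be the group of sections over the formal neighbourhood of $z=u$. By transport of structure, $\mathbb G_m$ acts compatibly on $\mathrm{Gr}$ and $L^+\underline{\mathcal G}$.

### 5.3. Proof of Theorem A

The extension $E/F$ is tame. So $E=E_0(\varpi_E)$, with $E_0/F$ unramified and $\varpi_E^{e'}=c\varpi$ for a unit $c$ of $E_0$. Put $R=O_E$ and $\mathbb A=\operatorname{Spec}R[w]$, mapping to the $u$-line by $u=c^{-1}w^{e'}$. Give $w$ the weight $N/e'$. The coordinate $w$ plays the role of $u$ in §3.

Specialization at $u=\varpi$ identifies finite étale covers of $\operatorname{Spec}O[u^{\pm1}]$ with tame étale $F$-algebras [PZ, §3]. Hence $\mu$ extends to a conjugacy class of cocharacters over $O_{E_0}[w^{\pm1}]$, and so over $R[w^{\pm1}]$.

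Let $X^\circ$ be the corresponding minuscule Schubert scheme. Étale locally on $w\ne0$, it is a constant flag scheme of $H$. So it is smooth and projective over $w\ne0$. It is stable under $\mathbb G_m$. Let $X$ be its schematic closure in $\mathrm{Gr}\times_{\mathbb A^1}\mathbb A$, and let $\mathcal H$ be the pullback of $\underline{\mathcal G}$ to $\mathbb A$.

*Verification of (F1).* Choose finitely many homogeneous generators of the graded Hopf algebra $\mathcal O(\underline{\mathcal G})$. They lie in a finitely generated graded subcomodule, by the argument of [Se, §1.5]. Its double dual $W$ is a graded free module, since $O[z]$ is regular of dimension two. The matrix coefficients of $W$ generate $\mathcal O(\underline{\mathcal G})$. So $\underline{\mathcal G}\to\mathrm{GL}(W)$ is a $\mathbb G_m$-equivariant closed immersion.

The induced map from $X$ to the Grassmannian of $\mathrm{GL}(W)$ is a proper monomorphism, hence a closed immersion. It lands in the ordinary Grassmannian of the graded free module $(z-u)^{-k}W/(z-u)^kW$ for some $k$. The Plücker embedding gives (F1).

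*Verification of (F2).* The flat group $L^+\underline{\mathcal G}$ preserves $X^\circ$, hence $X$. The kernel of its evaluation map to $\mathcal H$ is flat. This kernel acts trivially on $X^\circ$ because $\mu$ is minuscule, so it acts trivially on $X$. Thus $\mathcal H$ acts on $X$, and (F2) follows from Lemma 5.2.

*Verification of (F3).* Let $o$ be a fixed point over an algebraically closed field $\kappa$. It lies over $u=0$. The orbit map of the loop group gives a $\mathbb G_m$-equivariant surjection with open kernel
$$\operatorname{Lie}\underline{\mathcal G}\otimes\kappa((z))\to T_o(\mathrm{Gr}_0).$$
An element of degree $r$ has weight $-r$. So the tangent vectors of negative weight come from elements of positive degree. By (6), these elements lie in $\operatorname{Lie}L^+\underline{\mathcal G}$, which acts on $X$ through $\operatorname{Lie}\mathcal H$. This is (F3).

Apply Theorem 3.1 with $b=\varpi_E$. We obtain a log smooth projective $O_E$-scheme with an action of $\mathcal H_b=\mathcal G_{O_E}$ and an equivariant map to $X_b$. It is flat with generic fibre $\mathrm{Fl}_\mu$, so it maps to the closure of $\mathrm{Fl}_\mu$ in $X_b$. That closure is the Pappas–Zhu scheme. Our scheme is normal, so it maps to $M$. Now (L2) and Lemma 5.1 prove Theorem A. ∎

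### 5.4. Proof of Theorem C

We use convolution, as in the splitting models of Pappas–Rapoport (see [PRS]). By unramified base change and (L1), we may assume that $G=\operatorname{Res}_{K/F}G'$, where $K/F$ is totally ramified and $G'$ is tame, quasi-split and residually split.

Let $f(z)$ be the Eisenstein polynomial of a uniformizer of $K$. Levin's construction [Le] uses a group scheme $\underline{\mathcal G}'$ over $O[z]$ of the kind described in §5.2, whose Weil restriction from $O[z]/(f)$ is $\mathcal G$. His model is the closure of $\mathrm{Fl}_\mu$ in the Grassmannian of $\underline{\mathcal G}'$-torsors trivialized away from $f=0$.

Choose a finite extension $L/E$ that contains the roots $\varpi_1,\dots,\varpi_d$ of $f$ and all their $e$-th roots. Write $\mu=(\mu_i)$ accordingly. Apply §5.3 to $\mu_i$ over $O_L[w]$, with $w^e=u$ and $b=\varpi_i^{1/e}$.

This gives log smooth projective $O_L$-schemes $N_i$, with $L^+\underline{\mathcal G}'$-equivariant maps to the Grassmannian at $u=\varpi_i$. The action on $N_i$ factors through the fibre $\underline{\mathcal G}'_{\varpi_i}$. Since $N_i$ is normal and this group is smooth and affine with connected fibres, $N_i$ has a linearized ample line bundle [Su, §1].

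Start with $Z_0=\operatorname{Spec}O_L$ and the trivial torsor $\mathcal E_0$. Given $Z_{i-1}$ and a torsor $\mathcal E_{i-1}$ on $\mathbb A^1_{Z_{i-1}}$, let $Z_i\to Z_{i-1}$ be the twist of $N_i$ by the torsor $\mathcal E_{i-1}|_{z=\varpi_i}$. It is projective over $Z_{i-1}$. By equivariance and Beauville–Laszlo gluing, it carries a modification $\mathcal E_i$ of $\mathcal E_{i-1}$ along $z=\varpi_i$.

The scheme $Z_d$ is étale locally isomorphic to $\prod N_i$. So it is flat, and its normalization is log smooth by (L1). The torsor $\mathcal E_d$ defines a map from $Z_d$ to Levin's Grassmannian. Since the $\varpi_i$ are distinct, this map identifies the generic fibre with $\prod\mathrm{Fl}_{\mu_i}=\mathrm{Fl}_\mu$.

The group of sections of $\underline{\mathcal G}'$ over the formal neighbourhood of $f=0$ acts on $Z_d$ by changing the initial trivialization. This action factors through $\mathcal G$ on the generic fibre, hence everywhere by flatness.

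So the normalization of $Z_d$ is a log smooth modification over $O_L$. Now (L3) and Lemma 5.1 prove Theorem C. ∎

## 6. Proof of Theorem D

First let $K_p$ be parahoric. For $p>2$, the groups of Shimura data of abelian type are essentially tame, because they are classical and involve no triality. By [KPZ, Thm 1.1.2 and Cor. 1.1.3], there is a smooth morphism
$$\mathscr S\to[M/\mathcal G_{\rm ad}].$$

Let $M'$ be a modification over $O_L$ given by Theorem A, B or C, and put
$$\mathscr S'=\mathscr S_{O_L}\times_{[M_{O_L}/\mathcal G_{\rm ad}]}[M'/\mathcal G_{\rm ad}].$$
The scheme $M'$ is normal, so it has a linearized ample line bundle [Su]. Hence $\mathscr S'$ is a scheme, projective over $\mathscr S_{O_L}$, with the same generic fibre.

The smooth morphism above consists of a $\mathcal G_{\rm ad}$-torsor over $\mathscr S$ with a smooth equivariant map to $M$. Since $\dim\mathscr S=\dim M$, an étale local section of the torsor that is transversal to the fibres of this map is étale over $M$. So $\mathscr S'$ is étale locally isomorphic to $M'$.

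Each component of the special fibre of $M'$ is stable under the connected group $\mathcal G_{\rm ad}$, so it defines a regular divisor on $\mathscr S'$. The normal crossings are therefore simple. This proves (1)–(3) at parahoric level. The same argument applies to the local model diagram of the Siegel moduli space with Iwahori level [dJ], for any $p$.

Finally, let $K_p$ be the pro-$p$ radical of an Iwahori subgroup. The quotient of the Iwahori subgroup by $K_p$ is the group of $\mathbb F_p$-points of a torus. So the Shimura variety is a finite étale Galois cover, of degree prime to $p$, of the one at Iwahori level.

Take a log smooth model $\mathscr S'$ at Iwahori level, over $O_E$ in the tame case and over some $O_L$ in general. The cover is tamely ramified along its special fibre. By log purity [Mo, Thm 3.3], the normalization of a log regular scheme in a tame cover of its interior is Kummer log étale over it. So the normalization of $\mathscr S'$ in our cover is log smooth. It is projective over $\mathscr S$. Now (L3) gives (1), and (L2) gives (2). ∎
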